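\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Wreath Conjecture for Almost All Uniformities]{The Wreath Conjecture for Almost All Uniformities: Factorizations into Tight Hamilton Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $n$ points on a circle and read them off $k$ at a time, going round until the first $k$-set reappears. The sets obtained form a \textit{wreath}. Baranyai and Katona conjectured that the edges of the complete $k$-uniform hypergraph $K_n^k$ can always be partitioned into wreaths. We prove that there is a constant $c>0$ such that, for every large $n$, the conjecture holds for all but $O(n^{1-c})$ values of $k$.

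For the same values of $k$, we show that $K_n^k$ has a factorization into tight Hamilton cycles if and only if $n$ divides $\binom nk$, as conjectured by Bailey and Stevens.
\end{abstract}

\maketitle

\section{Introduction}

A \textit{factorization} of a hypergraph is a partition of its edges into regular spanning sub-hypergraphs. Baranyai \cite{Bar} proved that $K_n^k$ has a factorization into perfect matchings whenever $k\mid n$. His proof can be viewed as amalgamating all the vertices and then detaching them one at a time. Bahmanian developed general detachment theorems, first for $k=3$ \cite{Bah1} and then for all $k$ \cite{Bah2}, and used the method to construct connected factors \cite{Bah3}. These theorems control the degrees and connectivity of the factors, but not their shape.

The main question about shape is the \textit{wreath conjecture} of Baranyai \cite{Bar} and Katona \cite{Kat}, which states that every $K_n^k$ has a factorization into wreaths. For $k\mid n$ this is Baranyai's theorem. For coprime $n$ and $k$ a wreath is a tight Hamilton cycle, and Bailey and Stevens \cite{BS} conjectured that a factorization into such cycles exists whenever $n\mid\binom nk$.

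The case $n=2k+1$ follows from a theorem of M\"utze, Standke and Wiechert on odd graphs \cite{MSW}. K\"uhn and Osthus \cite{KO} treated the weaker notion of a Berge cycle. For fixed $k$, Joos, K\"uhn and Sch\"ulke \cite{JKS} obtained approximate decompositions into tight Hamilton cycles. Petr and Turek \cite{PT} give an algebraic approach and further references. For large coprime $n$ and $k$, with $k/n$ bounded away from $0$, $1/2$ and $1$, we know of no case that was previously settled. In this paper we prove both conjectures for all large $n$ and almost all $k$.

Two difficulties arise in this range. There are exponentially many edges, so decomposition theorems for fixed uniformity \cite{GKLO,Kee} do not apply. Moreover, a random family of density below $1/n$ is unlikely to contain any tight Hamilton cycle, so a random-looking leftover cannot be made very small. We therefore group the vertices in pairs, and sort the edges into \textit{layers} according to the number of pairs they split. A tight Hamilton cycle can stay within one layer (two if $n$ is odd). We exhaust the layers one after another by a random process, and use transpositions of adjacent vertices to equalize the rates at which edges are covered. Only the extreme layers remain. They contain a negligible fraction of the edges and can be absorbed.

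Several ingredients adapt known ideas. The process is a weighted form of random greedy matching \cite{Rod,BB}. Moving the leftover into ever smaller families, and building absorbers from transformers, come from iterative absorption \cite{BKLO,GKLO}. Our equalization of rates is related to the regularity boosting of \cite{GKLO}. The use of a sparse network to absorb every possible leftover follows Montgomery \cite{Mon} and Delcourt and Postle \cite{DP}.

Section \ref{defs} contains the definitions and Section \ref{main} states the main theorem. Its consequences are derived in Section \ref{cons}, and it is proved in Section \ref{proof}. Section \ref{rem} describes the cases that we do not cover.

\section{Notation and More Precise Definitions}\label{defs}

Let $V$ be the vertex set and $\Omega$ the edge set of $K_n^k$. A \textit{family} is a subset $\mc X\subseteq\Omega$. Its \textit{degree vector} is $\deg\mc X=\sum_{A\in\mc X}1_A\in\Z^V$. For a function $f$ on $\Omega$ we put $f(\mc X)=\sum_{A\in\mc X}f(A)$ and $\deg f=\sum_Af(A)1_A$. The \textit{distance} between edges $A,B$ is $|A\setminus B|$, and balls and spheres refer to this distance. We write $C+x$ for $C\cup\{x\}$ and $C-x$ for $C\setminus\{x\}$.

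A \textit{cycle} is an ordering $(x_t)_{t\in\Z_n}$ of $V$. Its \textit{windows} are the edges $W_t=\{x_t,\dots,x_{t+k-1}\}$. Let $d\mid\gcd(n,k)$. The windows $W_t$ with $t$ in one residue class modulo $d$ form a \textit{$d$-wreath}. It has $n/d$ edges and degree vector
\[
w=(k/d,\dots,k/d).
\]
A $1$-wreath is a \textit{tight Hamilton cycle}, and a $\gcd(n,k)$-wreath is a \textit{wreath}. A family is \textit{decomposable} if it can be partitioned into $d$-wreaths.

A \textit{link} is a tuple $(x,y,C,a,b)$ in which $|C|=k-1$, $b\in C$, and $x,y,a$ are distinct vertices outside $C$. It has \textit{direction} $(x,y)$ and \textit{core} $C$. Its four \textit{members} are its \textit{tail} $C+x$, its \textit{head} $C+y$, and its \textit{stubs} $C+a$ and $C-b+x+y$.

The \textit{switch} of a cycle at position $t$, where $x=x_{t-1}$ and $y=x_t$, consists of the \textit{left} and \textit{right} links
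\[
(x,y,W_{t-k}-x,\;x_{t-k-1},\;x_{t-k})\qquad\text{and}\qquad(y,x,W_t-y,\;x_{t+k},\;x_{t+k-1}).
\]
The tails are $W_{t-k}$ and $W_t$, and the stubs are $W_{t-k\pm1}$ and $W_{t\pm1}$. To \textit{perform} the switch is to interchange $x$ and $y$ in the cycle. This replaces the two tails by the two heads and changes no other window. Two links $(x,y,C,a,b)$ and $(y,x,C',a',b')$ form a switch of some cycle whenever $C+a$ and $C'+a'$ are disjoint.

\begin{example}\textup{Let $n=8$, $k=3$ and $x_t=t$. The switch at position $3$ has links $(2,3,\{0,1\},7,0)$ and $(3,2,\{4,5\},6,5)$. Performing it replaces the windows $012$ and $345$ by $013$ and $245$.}
\end{example}

\section{Statement of the Main Theorem}\label{main}

The complements of the edges of a $d$-wreath of $K_n^k$ form a $d$-wreath of $K_n^{n-k}$. So we may assume that $k\le n/2$.

\begin{theorem}\label{thm}
There are constants $c>0$ and $n_0$ with the following property. Suppose that $n\ge n_0$ and
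\begin{itemize}
\item[\textup{(A1)}] $n^{1-c}\le k\le n/2-n^{1-c}$;
\item[\textup{(A2)}] $|n-3k|\ge20$;
\item[\textup{(A3)}] $\gcd(n,k)\le\sqrt n$.
\end{itemize}
Let $d\mid\gcd(n,k)$. Then $K_n^k$ has a factorization into $d$-wreaths if and only if $n/d$ divides $\binom nk$.
\end{theorem}

\section{Factorization Consequences}\label{cons}

We may take $c<1/3$. Throughout this section $n\ge n_0$, and $k$ is called \textit{good} if $\min(k,n-k)$ satisfies (A1)--(A3).

\subsection{Wreaths and tight Hamilton cycles}

\begin{theorem}\label{wreath}
All but $O(n^{1-c})$ values of $k\in\{1,\dots,n\}$ are good. For every good $k$,
\begin{itemize}
\item[\textup{(i)}] $K_n^k$ has a factorization into wreaths, and
\item[\textup{(ii)}] $K_n^k$ has a factorization into tight Hamilton cycles if and only if $n\mid\binom nk$.
\end{itemize}
\end{theorem}
\begin{proof}
Conditions (A1) and (A2) exclude $O(n^{1-c})$ values. Since $n$ has $n^{o(1)}$ divisors, (A3) excludes at most $n^{1/2+o(1)}$ values. The identity $k\binom nk=n\binom{n-1}{k-1}$ shows that $n/\gcd(n,k)$ divides $\binom nk$. Now apply Theorem \ref{thm} with $d=\gcd(n,k)$ and with $d=1$.
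\end{proof}

The edges $W_0,W_k,W_{2k},\dots$ of a wreath form a cycle in the Kneser graph. Hence, for good $k<n/2$, the Kneser graph $K(n,k)$ has a $2$-factor all of whose cycles have length $n/\gcd(n,k)$.

\subsection{Factorizations of $\lambda K_n^k$}
In the coprime case, the obvious necessary conditions for a factorization with given degrees (compare \cite{Bah1,Bah2}) already allow every factor to be built from tight Hamilton cycles.

\begin{theorem}
Let $k$ be good and coprime to $n$. The $\lambda$-fold hypergraph $\lambda K_n^k$ has a factorization into factors of degrees $r_1,\dots,r_s$, each an edge-disjoint union of tight Hamilton cycles, if and only if
\begin{itemize}
\item[\textup{(i)}] $k\mid r_in$ for each $i$, and
\item[\textup{(ii)}] $\sum_ir_i=\lambda\binom{n-1}{k-1}$.
\end{itemize}
\end{theorem}
\begin{proof}
Necessity follows by counting degrees. Conversely, (i) gives $k\mid r_i$. Apply Theorem \ref{wreath} to each copy of $K_n^k$, and give $r_i/k$ of the cycles to the $i$th factor.
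\end{proof}

\section{Proof of the Main Theorem}\label{proof}

Necessity is clear. For sufficiency we need two known results, besides the standard Chernoff, bounded differences and Doob inequalities.

\begin{lemma}[Freedman \cite{Fre}]\label{freedman}
Let $(M_i)$ be a martingale with $M_0=0$ and $|M_i-M_{i-1}|\le b$. The probability that $|M_i|\ge a$ at some time when the sum of the conditional variances is at most $v$ does not exceed $2\exp(-a^2/(2v+2ab))$.
\end{lemma}

\begin{lemma}[Bene\v s \cite{Ben}]\label{benes}
For $M=2^a$, $a\ge1$, there is an acyclic digraph of bounded degree with $O(aM)$ nodes, $M$ sources and $M$ sinks, in which any $j$ sources can be joined to any $j$ sinks by $j$ disjoint directed paths.
\end{lemma}

If Theorem \ref{thm} is false, there is a sequence of counterexamples satisfying (A2) and (A3), with $n\to\infty$ and
\[
k\ge n/D,\qquad n-2k\ge n/D,\qquad \log n\le D=n^{o(1)},
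\]
where $D$ is an integer. All asymptotic notation refers to this sequence. Choose $\delta,\eps$ so that each of
\[
\log D,\qquad\log(1/\delta),\qquad\log(1/\eps),\qquad\log n
\]
is of smaller order than the next. A quantity is \textit{negligible} if it is $n^{-\omega(1)}$. Put
\[
L=D^5,\qquad H=\Big\lceil \log n\big/\sqrt{\log D\,\log(1/\delta)}\Big\rceil .
\]
Then $H=o(\log n)$, $D^H=n^{o(1)}$, and $\delta^H$ is negligible.

An event is \textit{almost certain} if it fails with probability at most $\exp(-n^{1.1})$. We shall use only $\exp(O(n\log n))$ such events, all specified in advance, so they hold simultaneously with probability $1-o(1)$. If $X_i\in[0,b]$ is an adapted sequence, then $\exp\big(\sum_i(X_i-2\E[X_i\mid\text{past}])/b\big)$ is a supermartingale. So, almost certainly,
\begin{equation}\label{chernoff}
\sum_iX_i\le2\sum_i\E[X_i\mid\text{past}]+n^{1.15}b.
\end{equation}

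The proof has six parts. Section \ref{layers} introduces the layers, and Section \ref{probes} proves a concentration lemma for random removal processes. Section \ref{templates} constructs cycles that stay in one or two layers, and Section \ref{absorber} sets aside an absorber. Section \ref{rates} shows how to equalize the rates at which edges are covered. Section \ref{march} exhausts the layers.

\subsection{Layers}\label{layers}
Partition $V$ into \textit{pairs} $\{x,\bar x\}$, with one vertex $\infty$ left over if $n$ is odd. Let $G$ be the group of permutations preserving this partition. A pair is \textit{full}, \textit{split} or \textit{empty} in a set if the set contains two, one or none of its vertices. The \textit{layer} $\Lambda_\tau$ consists of the edges with $\tau$ split pairs. Every nonempty layer is a $G$-orbit. If $n$ is even, only the layers with $\tau\equiv k\pmod2$ are nonempty. If $n$ is odd, the other layers consist of the edges containing $\infty$.

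The \textit{height} of $\Lambda_\tau$ and of its edges is
\[
h=\min(\tau,k-\tau)-\lceil\delta n\rceil .
\]
There are two \textit{sides}, $\tau\le k/2$ and $\tau>k/2$. The \textit{working layers} are the nonempty layers of height at least $-10$.

If the edges of $\Lambda_\tau$ have $\phi$ full and $\eta$ empty pairs, then $\eta\ge n/(3D)$ and $|\Lambda_\tau|=2^\tau\lfloor n/2\rfloor!/(\phi!\,\tau!\,\eta!)$. Hence
\begin{equation}\label{sizes}
\frac{|\Lambda_{\tau+2}|}{|\Lambda_\tau|}=\frac{4\phi\eta}{(\tau+1)(\tau+2)},\qquad\text{and for odd $n$,}\qquad
\frac{|\Lambda_{\tau+1}|}{|\Lambda_\tau|}\in\Big\{\frac{2\phi}{\tau+1},\frac{2\eta}{\tau+1}\Big\}.
\end{equation}
Up to a factor $D^{O(1)}$, the sizes therefore increase until $\tau^*=k(n-k)/n$ and decrease afterwards. Below height $\delta n$, climbing by $s$ on either side multiplies the size by at least $D^{-O(1)}\delta^{-0.9\lfloor s/2\rfloor}$. In particular, a negligible fraction of all edges have height at most $0$. Between working layers, the two ratios in (\ref{sizes}) lie in $[\delta^3,\delta^{-3}]$ and $[\delta^{1.1},\delta^{-1.1}]$ respectively.

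\begin{lemma}\label{climb}
Choose a uniformly random cycle with $W_0=A$, and let $t_0=\lceil\delta^{1/3}n\rceil$. Except with negligible probability,
\begin{itemize}
\item[\textup{(i)}] $h(W_t)\ge\delta n$ for $t_0\le t\le n-t_0$;
\item[\textup{(ii)}] if $h(A)\le\delta^{1/4}n$ and $0\le s\le t\le t_0$, then $h(W_t)-h(W_s)$ and $h(W_{-t})-h(W_{-s})$ are at least $-H$, and are at least $\log n$ when $t-s\ge L$.
\end{itemize}
If $h(A)\le\delta^{1/4}n$, then with probability at least $D^{-3}$,
\begin{itemize}
\item[\textup{(iii)}] $h(W_{\pm t})\ge h(A)+2$ for $1\le t\le L$.
\end{itemize}
\end{lemma}
\begin{proof}
In (i), $W_t\setminus A$ is a uniform $j$-subset of $V\setminus A$ with $t_0\le j\le k$. Among the pairs empty in $A$, the expected numbers that are full and split in $W_t$ are both at least $\delta^{2/3}n/(4D)$. So (i) follows by concentration.

For (ii), expose the windows in turn. The leaving vertex is uniform among the remaining vertices of $A$, and the entering vertex is uniform among those not yet seen. Suppose first that only $O(\delta^{1/4}n)$ pairs are split. Then the height rises by two unless one of these vertices lies in a split pair or is $\infty$. Otherwise only $O(\delta^{1/4}n)$ pairs are full. Then the height can fall only if the leaving vertex lies in a full pair or is $\infty$, and it rises by two if a split vertex leaves and the partner of another enters.

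Thus, given the past, each step gains two with probability at least $1/(2D)$, and loses (at most two) with probability at most $\delta^{1/5}$. Except with negligible probability, every $L$ consecutive steps contain at least $D^3$ gains and fewer than $H/2$ losses. This proves (ii). For (iii), ask for a gain at the first step in each direction and no loss in the next $L$ steps.
\end{proof}

Consequently, if $A$ is any edge and $B$ is uniform on the sphere of radius $j$ about $A$, then except with negligible probability,
\begin{equation}\label{sphere}
h(B)\ge\min(h(A),\delta n)-H,\quad\text{and}\quad h(B)\ge\min(h(A)+\log n,\delta n)\ \text{ if }j\ge L.
\end{equation}

\subsection{Removal processes}\label{probes}
A family is \textit{slim} if it has $O(n)$ edges, and $O(\rho)$ edges in every ball of radius $1\le\rho\le\log n$. The implied constants are fixed and large. Let $f\ge0$ be a function on $\Omega$ with $f(\Omega)\le n^{O(1)}$.
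\begin{itemize}
\item $f$ is \textit{local} if $f=O(n^{-1.9})$ and, for each constant $s$, we have $f\le n^{-s}$ outside $O_s(1)$ balls of radius $O_s(1)$.
\item $f$ is \textit{flat} if $f\le n^{-48}$.
\item $f$ is a \textit{test} if it is a probability distribution on one working layer and $f\le n^{-50}$.
\end{itemize}
Put $\beta=n^{-1.8}$ in the local case and $\beta=n^{-46}$ in the flat case. Then $f(Y)\le\beta$ for every slim $Y$.

For a distribution $\nu$ on families $T$, write $\nu(\chi)=\sum_T\nu(T)\chi(T)$. Its \textit{intensity} is the function $\nu(A)=\Prob_\nu(A\in T)$. A \textit{probe} is a distribution on slim families lying in working layers with at most three consecutive indices, whose intensity is local or flat, and which has the following property. For every constant $s$ there is a constant $C_s$ such that
\begin{equation}\label{tail}
\Prob_\nu(|T\cap U|\ge C_sj)\le n^{-j}\qquad\text{for all integers $j\ge1$ and all families $U$ with $|U|\le n^s$}.
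\end{equation}
This is automatic when $|T|=O(1)$. Put $z=\eps^{-5}=n^{o(1)}$. For $0\le\chi\le1$ and $|U|\le n^{O(1)}$, (\ref{tail}) gives
\begin{equation}\label{zbound}
\nu(\chi z^{|T\cap U|})\le n^{o(1)}\nu(\chi)+n^{-101}.
\end{equation}

We shall remove edges from $\Omega$ in a sequence of random steps. Edges not yet removed are \textit{free}. Each \textit{ordinary} step removes a slim family, possibly empty. There is also one \textit{exceptional} step, which may remove any family. From time to time a working layer is declared \textit{frozen}.

A step \textit{hits} $T$ if it removes an edge of $T$ whose layer is not frozen. Let $\kappa_i(T)$ be the probability, given the past, that the ordinary step $i$ hits $T$. Let $\kappa_i(A,A')$ be the corresponding probability that it hits both $A$ and $A'$. At any time put
\[
Z(T)=\begin{cases}0&\text{if $T$ has been hit,}\\ \prod_i(1-\kappa_i(T))^{-1}&\text{otherwise,}\end{cases}
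\]
where the product is over the ordinary steps so far. Apart from the exceptional step, $Z(T)$ is a martingale. Within the working layers we require:
\begin{itemize}
\item[(C1)] $\kappa_i(T)\le n^{-1.5}$ for every slim $T$;
\item[(C2)] $\sum_i\kappa_i(A)\le\log(1/\eps)+1$ for every edge $A$;
\item[(C3)] $\sum_i\kappa_i(A,A')\le n^{-1/2}$ for $A\ne A'$, and this sum is at most $n^{-10}$ if the distance between $A$ and $A'$ exceeds $\rho_0$.
\end{itemize}
Here $\rho_0$ is a large absolute constant, and edges at distance greater than $\rho_0$ are called \textit{far apart}. We halt the process before any step that would violate these conditions. We shall see later that it is unlikely to halt.

\begin{lemma}\label{conc}
Fix a probe $\nu$ and a function $0\le\chi\le1$. Almost certainly, at all times,
\begin{itemize}
\item[\textup{(i)}] $\nu(\chi Z)\le n^{o(1)}\nu(\chi)+n^{-100}$;
\item[\textup{(ii)}] $\nu(Z)=1\pm n^{0.6}\sqrt\beta$, apart from the amount lost at the exceptional step.
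\end{itemize}
Moreover, if $T$ is a slim family in the working layers and $T_0\subseteq T$ has bounded size, then
\begin{equation}\label{factor}
Z(T)=(1\pm n^{-0.4})Z(T_0)Z(T\setminus T_0).
\end{equation}
\end{lemma}
\begin{proof}
Suppose that a step hits two families with probabilities $a,b\le1/2$, and hits both with probability $r$. Then
\begin{equation}\label{abr}
\frac{1-a-b+r}{(1-a)(1-b)}=1+\frac{r-ab}{(1-a)(1-b)}\le e^{4r}.
\end{equation}
The identity here and (C1)--(C3) give (\ref{factor}).

For (i) we may pretend that the exceptional step hits nothing. Let $m=\lceil n^{1.2}\rceil$, and let $T_1,\dots,T_m$ be slim. Let $U_j$ consist of the edges within distance $\rho_0$ of $T_1\cup\dots\cup T_{j-1}$, so $|U_j|\le n^{O(1)}$. Apply (\ref{abr}) to $T_j$ and $T_1\cup\dots\cup T_{j-1}$, as (C1) permits. By (C2) and (C3), the sum of $r$ over all steps is at most $|T_j\cap U_j|(\log(1/\eps)+1)+o(1)$. Therefore
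\begin{equation}\label{moment}
\prod_{j=1}^mZ(T_j)\le Z(T_1\cup\dots\cup T_m)\prod_{j=1}^m2z^{|T_j\cap U_j|}.
\end{equation}
The first factor on the right has mean $1$. Summing over $T_m,\dots,T_1$, in that order, gives
\[
\E\big[\nu(\chi Z)^m\big]\le\Big(2\max_U\nu(\chi z^{|T\cap U|})\Big)^m .
\]
Now (i) follows from (\ref{zbound}) and Doob's maximal inequality.

For (ii), we stop when (i) first fails for $\chi=1$ or for some $\chi=1[A\in T]$. Let $J_i$ be the sum of $\nu(T)Z(T)$, just before step $i$, over the families $T$ hit at that step. Let $\mc N=\{A:\nu(A)\ge n^{-60}\}$. By (\ref{tail}), $\sum_{A\in\mc N}\nu(A)=O(1)$. Let $J_i'$ be the sum of $\nu(A)$ over the edges $A\in\mc N$ hit at step $i$. By (i),
\[
J_i\le n^{o(1)}J_i'+n^{-57}\le n^{o(1)}\beta,\qquad\text{so}\qquad J_i^2\le n^{o(1)}\beta J_i'+n^{-57}J_i .
\]
By (C2), $\sum_i\E[J_i'\mid\text{past}]\le n^{o(1)}$.

Next consider $S=\sum_i\E[J_i\mid\text{past}]$. At any time, the expected future contribution of $T$ to $S$ is at most $\nu(T)Z(T)\cdot O(n\log(1/\eps))$, by the martingale property and (C2). So the expected future increase of $S$ is always at most $n^{1.2}$. Repeated use of Markov's inequality shows that $S\le n^3$ almost certainly.

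The martingale increments of $\nu(Z)$ are thus at most $n^{o(1)}\beta$, and so is the sum of their conditional variances. Lemma \ref{freedman} gives (ii).
\end{proof}

\subsection{Construction of the templates}\label{templates}
The working layers will be exhausted in \textit{stages}, in order of increasing $\tau$. In stage $\tau$ the \textit{current layers} are $\Lambda_\tau$ and, if $n$ is odd, $\Lambda_{\tau-1}$. They are required to be working layers. The \textit{old} layer is the current layer of least index. In every stage but the first, $\Lambda_{\tau-2}$ is the \textit{hole layer}.

A link $(x,y,C,a,b)$ has \textit{type} $ij$ if $x,y,a,b$ lie in four different pairs and
\[
1_C(\bar x)=1_C(\bar a)=i,\qquad1_C(\bar y)=1_C(\bar b)=j .
\]
Its stubs then lie in the layer of its tail. The links of one type with tails in one layer form a $G$-orbit. We distinguish three kinds of link.
\begin{itemize}
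\item An \textit{inner link} has type $00$ or $11$ and its tail in a current layer. Its head lies in the same layer.
\item A \textit{basic link} is an inner link of type $00$ whose core avoids $\infty$.
\item A \textit{hole link} has type $01$ and its tail in $\Lambda_\tau$. Its head lies in the hole layer. There are no hole links in the first stage.
\end{itemize}

\begin{lemma}\label{template}
For each stage there are a cycle and a set of its switches $s_t$, $t\in P$, with the following properties. Here $T_\tau$ denotes the family of all windows of the cycle and all heads of these switches.
\begin{itemize}
\item[\textup{(B1)}] Every window lies in a current layer. The switches move disjoint sets of vertices and have no common members.
\item[\textup{(B2)}] Every right link is basic, and every left link is an inner link or a hole link. Each orbit of inner or hole links contains $\delta^{O(1)}n$ of the left links.
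\item[\textup{(B3)}] Let $s_t$ move $x,y$ and have cores $C,C'$, and put $C''=V\setminus(C\cup C'\cup\{x,y\})$. For any two of $C,C',C''$, not necessarily distinct, at least $\delta^4n$ pairs have one vertex in the first and the other in the second.
\item[\textup{(B4)}] Let $g\in G$ be uniform, conditioned on the image of one edge of $T_\tau$, or on the image of one switch $s_t$. Then the remaining edges of $gT_\tau$ form a local probe. In the first case, the balls in the definition of locality are centered at the given image.
\end{itemize}
\end{lemma}
\begin{proof}
We describe the cycle by drawing the pairs as chords on the set $\Z_n$ of positions.

\textit{Labels.} Put $q=\delta^2$, and mark each position independently with probability $q$. By (A3), the orbits of $t\mapsto t+k$ have length at least $\sqrt n$. Along each orbit, label the positions between consecutive marks alternately O and C, starting with O. If their number is odd, label the last one F instead. Label the marks F. Thus
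\begin{equation}\label{OC}
\text{$t$ has label O if and only if $t+k$ has label C.}
\end{equation}
With probability $1-o(1)$, consecutive marks are at most $\delta^{-3}$ steps apart, and some three consecutive positions of an orbit are marked. By the bounded differences inequality we may also assume that, in every interval of $\Z_n$, each label and each pattern of two adjacent labels occurs within $n^{0.6}$ of its expected number of times. The label F has density $\Theta(q)$. Each of the patterns FF, CC and FC has density $q^{O(1)}$, since it can be forced by prescribing whether at most six positions are marked.

If $n$ is odd, choose positions $t-k,t,t+k$ labeled F, and put $\infty$ at $t$. If the edges of $\Lambda_\tau$ contain $\infty$, relabel $t-k$ as O and $t+k$ as C.

\textit{Chords.} An even number of positions labeled F remain. Join each to the one halfway round their cyclic list. These chords have length $n/2+O(n^{0.7})$, so they are never full in a window. We shall join each O to a C that follows it at distance less than $k$. In passing from $W_t$ to $W_{t+1}$, a full pair is then lost exactly when $t$ has label O, and one is gained exactly when $t+k$ has label C. By (\ref{OC}), all windows avoiding $\infty$ have the same number $\phi$ of full pairs. Those containing $\infty$ have $\phi-1$ if we relabeled, and $\phi$ otherwise.

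Cut $\Z_n$ into $\lfloor n^{0.3}\rfloor$ nearly equal intervals. In each, join $\lceil qn^{0.7}\rceil$ labels O in the first third to labels C in the last third. Call these chords \textit{short}. List the remaining positions labeled O and C in order as $(o_i)$ and $(c_i)$, extended periodically to $\Z$. Join $o_i$ to $c_{i+j}$ for a fixed $j$. These \textit{long} chords all have length $\ell+O(n^{0.7})$, for some $\ell$ depending on $j$.

A chord of length $l<k$ is full in $k-l$ windows. Hence $\phi=(k-\ell)/2+O(qn)$. Raising $j$ by one adds $n$ to the total length, and so lowers $\phi$ by exactly one. We can therefore choose $j$, with $qn\le\ell\le k-qn$, so that all windows lie in the current layers.

Divide the long chords, and separately the F-chords, into groups of about $\sqrt n$ consecutive chords. Permute the second endpoints randomly within each group. This preserves everything said so far, and for some outcome only $O(\sqrt n)$ chords have length within $10$ of $\pm2k$ modulo $n$. So for all but $O(\sqrt n)$ positions $t$, the positions within distance $3$ of $t-k$, $t$ and $t+k$ lie on distinct chords.

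At such a $t$, the patterns FF, CC and FC on $t-1,t$ give left links of types $00$, $11$ and $01$ by (\ref{OC}). In each case the right link has type $00$. For odd $n$, each of the conditions $\infty\in C$ and $\infty\in C''$ holds on an interval of at least $n/(2D)$ positions. We can thus choose $P$ greedily so that (B2) holds and the triples $\{t-k,t,t+k\}$, $t\in P$, are at mutual distance at least $10$. This gives (B1).

In (B3), the short chords supply the pairs inside each set. The long chords with an endpoint near the boundary of two sets supply the pairs between them.

\textit{Locality in \textup{(B4)}.} We may assume that $g$ is uniform in the stabilizer of the given edge or switch, which we call the \textit{root}. The root divides $\Z_n$ into two or three arcs, up to a bounded number of vertices. Sort the pairs into classes according to the arcs containing their vertices. For a switch, omit the six pairs named in its links. There are at most six classes, each of size at least $\delta^5n$. The stabilizer permutes the pairs of each class arbitrarily.

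Let $A\in T_\tau$ be outside the root. Suppose that one of its two ends is at distance at least $n^{0.8}$ from all ends of the arcs. Then one class contains $n^{0.6}$ short chords inside $A$ and as many outside $A$. So the orbit of $A$ has size at least $2^{n^{0.6}}$.

Otherwise $A$ differs from one of the arcs on $s=O(n^{0.8})$ pairs in the classes, and its orbit has size at least $(\delta^5n/s)^s$. We claim that $s\ge2$. If the root is an edge, this holds because no chord has length $O(1)$ or $k+O(1)$. If the root is $s_t$ and the arc is $C$, then $A$ differs from it at the positions $t-k-2,t-2$, or at $t-k+1,t+1$. The case of $C'$ is symmetric. If the arc is $C''$, then $s\ge|n-3k|/2-6\ge2$ by (A2). There are $O(s)$ edges $A$ for each $s$, so the intensity is local.

\textit{Property \textup{(\ref{tail})}.} Let $r$ be a large constant, depending on $s$. Suppose that $|gT_\tau\cap U|\ge C_sj$, where $C_s$ is large in terms of $r$. We can greedily find $j'=j+24$ edges $A_i\in T_\tau$ with $gA_i\in U$ whose ends are more than $3r$ apart.

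Let $I_i$ consist of $2r+1$ positions just inside the left end of $A_i$. The pattern of membership in $A_1,\dots,A_{j'}$ is constant on $I_i$. Since $2k<n$, different $I_i$ have different patterns. Divide each class into cells according to the two patterns of a pair. Each $I_i$ meets at least $r-6$ pairs in the classes, and each cell meets at most two of the $I_i$. Hence the sum of $\min(|\text{cell}|,r)$ over all cells is at least $rj'/3$.

For $M=m_1+m_2+\cdots$ with $m_1$ largest, we have
\[
\binom M{m_1,m_2,\dots}\ge\Big(\frac M{er}\Big)^{\sum_{i\ge2}\min(m_i,r)} .
\]
To see this, move elements into the largest part until all other parts have size at most $r$. So the orbit of $(A_1,\dots,A_{j'})$ has size at least $n^{0.9r(j'/3-6)}$. The probability in (\ref{tail}) is therefore at most
\[
(3n|U|)^{j'}n^{-0.9r(j'/3-6)}\le n^{-j}.\qedhere
\]
\end{proof}

\subsection{Construction of the absorber}\label{absorber}

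\begin{lemma}\label{abs}
There is a sequence of ordinary steps, followed by the exceptional step, that removes a family $\mc D$. With probability $1-o(1)$ it does not halt, and the following hold for all the tests and probes that we use.
\begin{itemize}
\item[\textup{(D1)}] The free edges in the working layers form a regular family $\mc M$.
\item[\textup{(D2)}] If $\mc L$ is a family of free edges of height at most $0$ and $\deg(\mc L\cup\mc D)\in\Z w$, then $\mc L\cup\mc D$ is decomposable.
\item[\textup{(D3)}] Each working layer $\Lambda$ has a number $p_\Lambda\in[1-\delta^{1/3},1]$, with $1-p_\Lambda$ negligible if $h(\Lambda)\ge H$. Every test on $\Lambda$ gives the free edges weight $p_\Lambda\pm n^{-21}$, and every free $A\in\Lambda$ has $Z(A)=(1\pm n^{-0.28})/p_\Lambda$.
\item[\textup{(D4)}] The sums in \textup{(C2)} and \textup{(C3)} are at most $\delta^{1/3}$, $n^{-0.6}$ and $n^{-11}$ respectively. At the exceptional step, $\nu(Z)$ loses at most $n^{-1/2}$ for a local probe and at most $n^{-30}$ for a flat probe.
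\end{itemize}
\end{lemma}
\begin{proof}
\textit{Step 1: rising cycles.} For $h(A)\le10H$, a \textit{rising cycle} with root $A$ is a uniformly random cycle with $W_0=A$, conditioned on (i)--(iii) of Lemma \ref{climb}. All its other windows have height at least $h(A)+2$, and at most $2L$ of them have height in $(0,10H]$. Their intensity $\nu_A$ is at most $D^4$ times the unconditioned intensity, so it is local.

Put a particle on each edge of height at most $0$, and treat the particles in order of height. A particle at $A$ draws $R=D^2$ independent rising cycles with root $A$, one in each step. The windows other than the root are removed, if they are still free. Each of them with height in $(0,10H]$ receives a new particle.

A cycle is \textit{clean} if all these windows were free when it was drawn. If none of its $R$ cycles is clean, the particle draws one extra cycle, conditioned to be clean, and treats it in the same way. We halt if the probability of drawing a clean cycle ever falls below $1/2$. So an extra cycle is needed with conditional probability at most $2^{-R}$.

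Extra cycles and their descendants are called \textit{irregular}. The remaining cycles form independent trees, one for each initial particle. There are at most $10H+1$ generations, so each tree has $D^{O(H)}=n^{o(1)}$ cycles.

We compare this with a model in which every particle draws $4R$ independent rising cycles. Let $\chi$ be a function on rooted cycles with values in $[0,b]$, and let $\bar\chi$ be its expected sum in the model. Almost certainly,
\begin{equation}\label{branch}
\sum_{\text{cycles drawn}}\chi\le\bar\chi+n^{1.2}b,\qquad
\sum_{\text{irregular cycles}}\chi\le n^{-\omega(1)}\bar\chi+n^{1.2}b .
\end{equation}
Indeed, (\ref{chernoff}) bounds the sum over one generation by a sum over the preceding generation, with $b$ multiplied by $D^{O(1)}$, and we iterate. For the second bound, treat separately each generation in which the first extra cycle can occur. There a factor $2^{2-R}$ replaces $4R$.

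Let $j\le h(B)-2$, and put $s=h(B)-\min(j,0)$. Let $\mu_j(B)$ be the expected number of cycles in the model that contain $B$ and have a root of height at most $j$. We claim that
\begin{equation}\label{load}
\mu_j(B)\le\delta^{s/4}+n^{-\omega(1)} .
\end{equation}
The model is invariant under $G$. So the contribution of roots within distance $L$ of $B$ is at most $8RL$ times the number of particles of height at most $j$ on the side of $B$, divided by the size of the layer of $B$. By (\ref{sizes}), this is at most $D^{O(s)}\delta^{0.9\lfloor s/2\rfloor}\le\delta^{s/4}$. The same count shows that each edge carries at most $n^{o(1)}$ particles in expectation. By (\ref{sphere}), the possible roots form a negligible fraction of every sphere about $B$ of radius greater than $L$. This proves (\ref{load}).

Now apply (\ref{branch}) and (\ref{load}) to the following functions $\chi$.
\begin{itemize}
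\item Fix $A$. For a cycle whose root has height at most $h(A)$, let $\chi$ be the $\nu_A$-weight of its other windows, and otherwise let $\chi=0$. Then $b\le n^{-1.8}$ and $\bar\chi\le3L\delta^{1/2}=o(1)$. So a cycle drawn at $A$ is clean with probability $1-o(1)$.
\item Let $\chi$ be the probability that a rising cycle with the same root has both $A$ and $A'$ among its other windows. Then $b=O(n^{-1.9})$ and $\bar\chi\le n^{-0.8}$. Both are at most $n^{-13}$ if $A,A'$ are far apart. This gives the bounds for (C3).
\item Let $\chi=\nu_{\rm root}(T)$ for a slim family $T$ of heights at least $H$. Then $b\le n^{-1.8}$ and $\bar\chi$ is negligible. So $Z(T)\le2$ for every such $T$ in the support of one of our probes.
\end{itemize}

For a test $f$, expose the independent trees one at a time. Each removes $f$-weight at most $n^{-49+o(1)}$, and these weights have total expectation $o(1)$. By Lemma \ref{freedman}, the weight of their union is within $n^{-23}$ of its mean. By symmetry this mean depends only on the layer, and we call it $1-p_\Lambda$. It has the size claimed in (D3), by (\ref{load}). The irregular cycles add at most $n^{-40}$.

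The same argument, with $\chi=\nu_{\rm root}(A)$, shows that for free $A$ the sum $\sum_i\kappa_i(A)$ is within $n^{-0.3}$ of a number depending only on the layer. For every $A$ this sum is at most $\delta^{1/3}$. So $Z(A)$ is constant on the free edges of a layer up to a factor $1\pm O(n^{-0.3})$. Lemma \ref{conc}(ii), applied to a uniform edge of the layer, identifies the constant as $1/p_\Lambda$.

\textit{Step 2: bundles and networks.} Steps 2 and 3 describe the edges removed at the exceptional step. In Step 4 we show that they can be chosen distinct, free and of height at least $7H$.

Let $v\in\{0,\pm1\}^V$ have coordinate sum in $\{0,\pm k\}$. A \textit{bundle of charge $v$} is a family whose degree vector is congruent to $v$ modulo $w$. To construct one, add $w$ to $v$ if necessary, so that the coordinate sum is $jk$ with $0\le j\le n$. Take $j$ uniformly random edges. The remaining discrepancy is a sum of $O(n^2)$ vectors $1_y-1_x$. For each of these, take a random $d$-wreath through a random edge $C+x$ avoiding $y$, and replace that edge by $C+y$.

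For each edge $A$ that lies outside the working layers or was removed in Step 1, remove a bundle of charge $-1_A$. This gives (D1), since the rest of what we remove will have degree vector in $\Z w$. Let $\mc I$ consist of the edges of these bundles, together with the edges of height greater than $10H$ removed in Step 1.

The \textit{inputs} are the edges $A\in\mc I$, with values $1_A$, and $|\mc I|$ empty dummies, with value $-w$. Fix an edge $A_0$ and a vertex $x_0$. The vectors $1_{A_0}$ and $1_y-1_{x_0}$, $y\ne x_0$, form a basis in which every value has integer coordinates of absolute value at most $n$.

For each basis vector $v$, take a digraph from Lemma \ref{benes} with $\Theta(n|\mc I|)$ sources. An input whose $v$-coordinate is $j$ receives $j$ private sources if $j>0$, and $|j|$ private sinks if $j<0$. For each node $u$, remove bundles $u^+$ and $u^-$ of charges $v$ and $-v$. The following families are called \textit{relations}:
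\begin{itemize}
\item $u^+\cup u^-$, for each node $u$;
\item $u_1^+\cup u_2^-$, for each arc $u_1u_2$;
\item each input, together with $u^-$ for all its sources and $u^+$ for all its sinks.
\end{itemize}
Every relation has $n^{O(1)}$ edges and degree vector in $\Z w$. Every edge lies in $O(1)$ relations.

Suppose that $\mc L'\subseteq\mc I$ has degree vector $jw$. Activate the inputs in $\mc L'$ and $j$ dummies. Their values sum to zero, so each digraph has equally many active sources and sinks. Join these by disjoint paths. Take the relations of the active inputs, of the arcs on the paths, and of the nodes off the paths. These relations partition the union of $\mc L'$ and all the bundles $u^\pm$.

\textit{Step 3: absorbing one relation.} For each relation $\mc R$ we remove a family $\mc A_{\mc R}$ such that $\mc A_{\mc R}$ and $\mc A_{\mc R}\cup\mc R$ are both decomposable. A \textit{random path} between two sets of equal size is obtained by choosing a uniformly random midpoint of that size, and joining it to each of them by a uniformly random shortest path. Stubs of links are chosen uniformly at random. They are included in $\mc A_{\mc R}$ only if $d=1$.

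Take a union $\mc R'$ of random $d$-wreaths with $\deg\mc R'=\deg\mc R$. Match its edges with those of $\mc R$, and join each to its mate by a random path. Make every step of these paths into a link, directed from $\mc R'$ towards $\mc R$.

The directions of these links form a multidigraph on $V$ with equal in- and out-degrees. Split it into directed cycles. For each such cycle $y_1\dots y_j$ and each $2\le i<j$, add a \textit{triangle}: three links on a common random core, with directions $(y_1,y_{i+1})$, $(y_{i+1},y_i)$ and $(y_i,y_1)$. All the links can now be matched in couples with opposite directions.

Consider a couple with directions $(x,y)$, $(y,x)$ and cores $C$, $C^*$. Take a random path $C=C_0,\dots,C_l=C^*$ of $(k-1)$-subsets of $V\setminus\{x,y\}$. On each interior core put a \textit{digon}, that is, two links with directions $(x,y)$ and $(y,x)$ and with distinct stubs.

For each $i<l$, consider the $(x,y)$-link on $C_i$ and the $(y,x)$-link on $C_{i+1}$. Put a further digon on a random core, choosing this core and its two vertices $a$ disjoint from all members of these two links. Each of the two links forms a switch with one link of the new digon. Extend both switches to uniformly random cycles, and from each cycle take the $d$-wreath containing the two tails.

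Let $\mc A_{\mc R}$ be the union of all these $d$-wreaths. Every link belongs to exactly one switch. Now perform all the switches. The edges of the triangles, of the digons and of the interiors of the paths remain covered once each, and $\mc R$ is covered in place of $\mc R'$. Adding the $d$-wreaths of $\mc R'$ decomposes $\mc A_{\mc R}\cup\mc R$.

\textit{Step 4: making the choices.} We choose the edges in Steps 2 and 3 in successive \textit{pieces}. A piece has \textit{rank} $0$ if it is a single random edge, a $d$-wreath (possibly modified), or a triangle. The other pieces are as follows.
\begin{itemize}
\item Rank $1$: the interior and stubs of a path from $\mc R'$ to $\mc R$.
\item Rank $2$: the digons on $C_1,\dots,C_{l-1}$.
\item Rank $3$: a further digon and the new edges of its two $d$-wreaths.
\end{itemize}
A piece of positive rank has two \textit{roots}, namely the ends of its path or the tails of its two given links. Roots lie in $\mc I$ or in pieces of lower rank, and each edge is a root $O(1)$ times.

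For $f\ge0$, let $\bar f(A)$ be the sum over $j\ge1$ of the mean of $f$ on the sphere of radius $j$ about $A$. Each piece $Y$ has local intensity. It satisfies $\E f(Y)\le n^{O(1)}f(\Omega)/|\Omega|$ in rank $0$, and otherwise
\begin{equation}\label{piece}
\E f(Y)\le n^{O(1)}\sum_{\text{roots }A}\bar f(A).
\end{equation}
Indeed, up to conditions on $O(1)$ vertices, each half of a random path and each cycle has a distribution invariant under all permutations of $V$ that preserve its root. Also, every new edge near a root involves at least two freely chosen vertices.

With probability $1-o(1)$ the edges of a piece are distinct. Within one half of a path, two edges can coincide only if they are $O(1)$ steps apart, and they then do so with probability $O(n^{-1.9})$. Given a typical midpoint and one half, the other half has local intensity. In rank $3$, given the links and one cycle, the new edges of the other cycle have local intensity, by (A2). Every piece is slim. By (\ref{sphere}) and (\ref{piece}), with probability $1-o(1)$ all heights in a piece of rank $i$ are at least $(10-i)H$.

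We condition each piece on these properties and on consisting of free edges not chosen earlier. We halt if this event has probability less than $1/2$. We claim that, for a fixed local or flat $f$, almost certainly
\begin{equation}\label{light}
f(\{\text{removed edges of height at least }H\})\le\begin{cases}n^{-0.6}&\text{if $f$ is local,}\\ n^{-40}&\text{if $f$ is flat.}\end{cases}
\end{equation}
Let $b(f)$ be the maximum of $f$ on slim families. By (\ref{branch}) and (\ref{load}), Step 1 contributes at most $n^{1.2}b(f)+n^{-\omega(1)}$. By (\ref{chernoff}) the same is true of the pieces of rank $0$, since their number is a negligible fraction of $|\Omega|$.

For rank $i\ge1$, put $f'=\min(b(f),n^{O(1)}\bar f)$. By (\ref{chernoff}) and (\ref{piece}), the contribution is at most $n^{1.15}b(f)$ plus $O(1)$ times the $f'$-weight of $\mc I$ and the pieces of lower rank. If $f$ is local, then so is $f'$. In any case $f'(\Omega)\le n^{O(1)}$ and $b(f')=O(n)b(f)$. Three iterations prove (\ref{light}).

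Applied to the intensities of all possible pieces, (\ref{light}) shows that we do not halt. Applied to tests, it completes (D3). If a family $T$ in a probe is hit at the exceptional step, then all its heights are at least $H$, so $Z(T)\le2$. Hence (\ref{light}) also completes (D4).

\textit{Step 5: proof of \textup{(D2)}.} Go through the edges of $\mc L\cup\mc D$ of height at most $10H$, in order of height. If an edge $A$ is not yet covered, take a clean cycle with root $A$ and use its $d$-wreath through $A$. The other edges of this $d$-wreath lie in $\mc D$, are higher than $A$, and occur in no other clean cycle except as a root. So they have not been covered yet.

What remains is a family $\mc L'\subseteq\mc I$, together with all the bundles $u^\pm$ and all the families $\mc A_{\mc R}$. Hence $\deg\mc L'\in\Z w$. Steps 2 and 3 complete the decomposition.
\end{proof}

\subsection{Equalizing the rates}\label{rates}
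Consider a moment in stage $\tau$, and put $N=|\Lambda_\tau|$. The hole layer has been frozen, and its free edges are called \textit{holes}. Suppose that the following hold.
\begin{itemize}
\item[(E1)] Every test on a current layer or hole layer $\Lambda$ gives the free edges weight $p_\Lambda\pm n^{-10}$. On a current layer, $p_\Lambda\ge\eps/2$ and free edges have $Z(A)=(1\pm n^{-1/4})/p_\Lambda$. On the hole layer, $p_\Lambda\le\eps$ and holes have $Z(A)\ge1/(2\eps)$.
\item[(E2)] $\nu(Z)=1\pm n^{-1/4}$ for local probes, and $\nu(Z)=1\pm n^{-20}$ for flat probes.
\item[(E3)] Among the free edges of a current layer or hole layer, the degrees of any two vertices other than $\infty$ differ by at most $n^{-17}N$.
\end{itemize}
Here ``every test'' and ``probes'' refer to those used below. They are all determined by the templates and boundedly many edges and vertices.

Let $\Delta=e^{-n^3}$. A \textit{template step} chooses each $g\in G$ with probability
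\[
\Delta\,\frac{dN}{n|G|}\,Z(gT_\tau),
\]
and does nothing with the remaining probability. If $g$ is chosen, take the image under $g$ of the cycle of Lemma \ref{template}. Perform each switch $gs_t$ independently with some probability $\pi(t,gs_t)$. Then remove a uniformly random one of the $d$-wreaths of the resulting cycle.

A link or switch is \textit{free} if all its members are free. We require $\pi$ to vanish on switches that are not free. The \textit{rate} of an edge is its probability of removal divided by $\Delta$. For a current layer $\Lambda$, let $\sigma_\Lambda$ be $N/(n|\Lambda|)$ times the number of windows of the template cycle in $\Lambda$. By (\ref{sizes}), $\delta^2\le\sigma_\Lambda\le\delta^{-2}$.

Let $p$ be the least $p_\Lambda$ over the current layers. The letter $K$ denotes any quantity bounded by $(\delta p)^{-O(1)}$, so $K=n^{o(1)}$. We shall repeatedly use two observations.

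First, by (E1), (E2) and (\ref{factor}), a random family of $O(1)$ edges in the current layers with local intensity is free with probability at least $1/K$. Whenever we choose a ``random free'' object, we condition on such an event.

Second, before this conditioning our constructions commute with $G$. Starting from a uniform object, every link or switch they produce is therefore uniform on its orbit. A bounded number of conditionings multiplies probabilities by at most $K$. When individual vertices are chosen at random, they are taken from pairs not already moved or named in the construction.

A \textit{flow} $\xi$ is a real function on the free inner links. Its \textit{boundary} $\partial\xi$ is the function on $\Omega$ obtained by adding $\xi(e)$ at the head of each link $e$ and subtracting it at the tail. A \textit{weighting} $\zeta$ is a real function on the pairs $(t,s)$ with $t\in P$ and $s\in Gs_t$ free. Its boundary $\partial\zeta$ is defined in the same way, using both links of $s$. Put
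\[
\|\xi\|=\max_e|\xi(e)|\frac{|Ge|}N,\qquad\|\zeta\|=\max_{t,s}|\zeta(t,s)|\frac{n|Gs_t|}N .
\]
A switch is called an inner switch or a hole switch according to its left link.

\begin{lemma}\label{flow}
If $\deg\partial\xi=0$, then $\partial\xi=\partial\zeta$ for a nonnegative weighting $\zeta$ of inner switches with $\|\zeta\|\le K\|\xi\|$.
\end{lemma}
\begin{proof}
If an inner switch moves $x$ and $y$, then the permutation $(x\,y)(\bar x\,\bar y)\in G$ reverses both its links and preserves its set of members. So we may allow $\zeta$ to take negative values.

Let $f$ be a real function on $\Omega$. Write $\nabla f(e)=f(\text{head})-f(\text{tail})$, and put
\[
\mc E=\frac1n\sum_{t:\ s_t\text{ inner}}\ \E_{(e,e')\in Gs_t}\Big[1[(e,e')\text{ free}]\,\big|\nabla f(e)+\nabla f(e')\big|\Big].
\]
By the separation theorem it suffices to prove that $|\langle\partial\xi,f\rangle|\le K\|\xi\|N\mc E$ for every $f$. Neither side changes if we subtract a linear function $A\mapsto\sum_{x\in A}a_x$ from $f$. So it suffices to show that, after such a subtraction,
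\begin{equation}\label{goal}
\E_e\big[1[e\text{ free}]\,|\nabla f(e)|\big]\le K\mc E
\end{equation}
on each orbit of inner links. By (B2), for each orbit we can fix a position $t$ with its left link in that orbit, whose expectation in the definition of $\mc E$ is at most $K\mc E$.

Start with the position $t$ for the basic links. Let $x,y,C,C'$ be the direction and cores of a uniform switch in $Gs_t$. Choose a random free basic link $e_1$ of direction $(x,y)$ as follows: replace a random split vertex of $C$ by a random vertex of an empty pair, and choose random stubs. Independently obtain $e_2$, of direction $(y,x)$, from $C'$ in the same way. We claim that
\begin{equation}\label{five}
\E|\nabla f(e_1)+\nabla f(e_2)|\le K\mc E .
\end{equation}

Choose a random free switch $(\hat e_1,\hat e_2)\in Gs_t$ with the same directions, whose cores arise from $C,C'$ by exchanging a random full pair of $C$ with a random full pair of $C'$. Some $g\in G$ maps $e_1$ to $\hat e_1$ by permuting the pairs on which their cores differ and exchanging the corresponding pairs of their vertices $a$ and $b$.

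Let $e'$ be uniform subject to $(e_1,e')\in Gs_t$. By (B3), with probability $\delta^{O(1)}$ it avoids the pairs on which the cores differ and looks the same on the exchanged pairs. In that case $ge'=e'$, so $(\hat e_1,e')\in Gs_t$ as well. Choose a random free $e'$ of this kind. Symmetrically, choose a random free $e''$ with $(e'',e_2),(e'',\hat e_2)\in Gs_t$. The quantity in (\ref{five}) is the alternating sum of the corresponding quantities for the five switches
\[
(e_1,e'),\quad(\hat e_1,e'),\quad(\hat e_1,\hat e_2),\quad(e'',\hat e_2),\quad(e'',e_2).
\]
Each is free and has a distribution at most $K$ times the uniform one. This proves (\ref{five}).

For fixed $x,y$, let $F(C)=\E[\nabla f(e_1)\mid x,y,C]$, and let $c_{xy}$ be the mean of $F$. Then $c_{yx}=-c_{xy}$. By (\ref{five}) and Jensen's inequality, $\E|\nabla f(e_1)-F(C')|$ and $\E|F(C)-F(C')|$ are at most $K\mc E$. We next show that, for fixed $x,y$,
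\begin{equation}\label{poincare}
\E|F(C)-c_{xy}|\le\delta^{-O(1)}\,\E|F(C)-F(C')| .
\end{equation}
This is a path coupling argument \cite{BD}. Call two cores adjacent if one is the image of the other under an exchange of two pairs. The resulting graph is connected. The operator $\Phi F(C)=\E[F(C')\mid C]$ commutes with these exchanges. By (B3), given $C$, any two specified pairs are both empty in $C'$ with probability $\delta^{O(1)}$, and then their exchange fixes $C'$. So $\Phi$ contracts Lipschitz constants by a factor $1-\delta^{O(1)}$, and so does its adjoint. Applying this to the eigenvectors of $\Phi^*\Phi$ shows that $\Phi$ has $L^2$-norm at most $1-\delta^{O(1)}$ on functions of mean zero. This gives (\ref{poincare}) for indicator functions. Integrating over level sets gives it for all $F$.

On free links, the distribution of $e_1$ is at least the uniform one. We conclude that, for a uniform basic link $e$ with direction $(x,y)$,
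\begin{equation}\label{cxy}
\E_e\big[1[e\text{ free}]\,|\nabla f(e)-c_{xy}|\big]\le K\mc E .
\end{equation}

For uniform $x,y,u$ in three different pairs, choose a random free triangle of basic links with directions $(x,y)$, $(y,u)$, $(u,x)$. The values of $\nabla f$ on it sum to zero. So (\ref{cxy}) gives $\E|c_{xy}+c_{yu}+c_{ux}|\le K\mc E$.

Subtract from $f$ a linear function so as to minimize $\E|c_{xy}|$. Let $n'=2\lfloor n/2\rfloor-2$, and let $a_x$ be the mean of $c_{ux}$ over $u$ outside the pair of $x$. Summing over $u$ outside the pairs of $x$ and $y$, we have
\[
\sum_u(c_{xy}+c_{yu}+c_{ux})=n'(c_{xy}+a_x-a_y)+c_{x\bar y}+c_{\bar xy}.
\]
By minimality, $\E|c_{xy}|\le\E|c_{xy}+a_x-a_y|\le K\mc E+(2/n')\E|c_{xy}|$. Hence $\E|c_{xy}|\le K\mc E$, and (\ref{cxy}) gives (\ref{goal}) for the basic links.

For a free link $e$ in any other orbit, choose a random free right link $e'$ for it, using the position fixed for that orbit. Since $e'$ is basic, (\ref{goal}) follows from $|\nabla f(e)|\le|\nabla f(e)+\nabla f(e')|+|\nabla f(e')|$.
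\end{proof}

\begin{lemma}\label{equal}
Suppose that $\lambda=0$, or that $\lambda=100\delta^{-4}\log n$ and $p\ge\delta^2$. Then $\pi$ can be chosen so that every hole has rate $\lambda$, and all free edges of each current layer $\Lambda$ have a common rate $\lambda_\Lambda=(1+o(1))\sigma_\Lambda/p_\Lambda$. These rates are exact, except for an error of at most $n^{-12}$ on the old layer.
\end{lemma}
\begin{proof}
By (B4), (E1), (E2) and (\ref{factor}), for a free switch $s$ the mean of $Z(gT_\tau)$ over all $g$ with $gs_t=s$ is at least $1/2$. For a hole switch it is at least $1/(4\eps)$. So we can choose $\pi$ to change the rates by $\partial\zeta$, for any nonnegative weighting $\zeta$ of norm at most $1/2$ on inner switches and at most $1/(4\eps)$ on hole switches.

\textit{Routes.} Call the passage from the tail to the head of an inner link a \textit{move}. Two edges of a current layer at distance $j$ are joined by $O(j)$ moves. For free edges $A,B$ of one current layer at bounded distance, we define a random \textit{route} from $A$ to $B$. Take a uniformly random shortest sequence of moves $A=A_0,\dots,A_l=B$. Choose a random split vertex $u$ and a random vertex $v$ in an empty pair, and follow the sequence
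\[
A,\quad A_0-u+v,\quad\dots,\quad A_l-u+v,\quad B .
\]
Choose random stubs for its links, and condition on all of them being free. The members other than $A$ and $B$ have local intensity, so this conditioning is allowed.

For $A$ in a current layer, let $Q(A,\cdot)$ be uniform on the edges of that layer within distance $30$ of $A$. For $A$ in the hole layer, let it be uniform on the edges of $\Lambda_\tau$ within distance $30$. On each layer, the rows and the normalized columns of $Q$ are tests. To \textit{spread} an amount from $A$ is to send it along routes to a random free edge chosen from $Q(A,\cdot)$.

\textit{Smoothing.} Let $r(A)$ be the rate when $\pi=0$. On the free edges of a current layer $\Lambda$, (B4), (E1) and (E2) give $r(A)=\sigma_\Lambda/p_\Lambda\pm n^{-0.2}$. For a test $f$ on $\Lambda$, we have $\sum_Af(A)r(A)=\sigma_\Lambda(1\pm n^{-20})$. Indeed, this sum is $\sigma_\Lambda\nu(Z)$ for the flat probe $\nu$ that chooses $A$ from $f$ and then a uniform $gT_\tau$ having $A$ as a window.

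Spread the amount $r(A)-\sigma_\Lambda/p_\Lambda$ from each free $A$. This is a flow of norm at most $Kn^{-0.2}$. By (E1) and the last estimate, adding its boundary to $r$ gives $\sigma_\Lambda/p_\Lambda\pm n^{-9}$ on all free edges of $\Lambda$.

\textit{Holes.} Suppose that $\lambda>0$, so that $K$ and $\lambda$ are both $\delta^{-O(1)}$. For each hole $X$, distribute weight $\lambda$ according to a random free hole switch with head $X$, at a uniformly random hole position. This gives a weighting $\zeta_0$ of norm at most $K\lambda=o(1/\eps)$.

Besides giving $X$ rate $\lambda$, this lowers the rate of the left tail and creates a flow on the right link. Cancel that flow. Move the deficit along a route from the left tail to a random free edge chosen from $Q(X,\cdot)$. By (E1), the total deficit then received by a free edge of $\Lambda_\tau$ is within $n^{-9}$ of a constant, and is at most $K\lambda\eps$.

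We claim that this correcting flow has norm at most $K\lambda\eps=o(1/K)$. Carry out the construction without conditioning, starting from a uniform edge $X$ of the hole layer. Then condition on the value $e$ of the right link, or of one link of the route. The distribution of $X$ is invariant under the stabilizer of $e$. For the right link, $X$ is spread over a superpolynomially large orbit, by (B3). For a link of the route, $X$ is at bounded distance from its tail, and differs from it on at least two pairs not named in $e$. These are the pairs of $u$ and $v$ for a middle link. For the first or last link they exist because $X$ lies in a different layer.

In every case $X$ has local intensity. By (E1) and (E2), it is a hole with probability at most $4\eps$. This proves the claim.

\textit{The remaining error.} On the free edges of a current layer, the corrected rates now differ by $O(n^{-9})$ from their mean, which we call $\lambda_\Lambda$. Send the difference from each free edge to a uniformly random free edge of the same layer. To do so, take a uniformly random shortest sequence of moves, replace each interior edge by a random free edge one move away, and join consecutive edges by routes. There are $O(n)$ links, and each depends on only $O(1)$ conditionings. So this flow has norm at most $Kn^{-8}$.

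Let $\xi$ be the sum of the three flows. Then $r+\partial\zeta_0+\partial\xi$ takes exactly the required values. The vector $\deg r$ is constant, $\deg\partial\zeta_0=0$, and $\partial\xi$ sums to zero on each layer. So $\deg\partial\xi$ has coordinate sum zero and vanishes at $\infty$. By (E3), its coordinates are at most $n^{-17+o(1)}N$ in absolute value.

Write $-\deg\partial\xi$ as a combination of vectors $1_y-1_x$, with $x,y$ in different pairs and with coefficients at most $n^{-16+o(1)}N$. Distribute each coefficient evenly over the free links of type $00$ and direction $(x,y)$ in the old layer. This gives a flow $\xi'$ with $\|\xi'\|\le n^{-13}$ and $|\partial\xi'|\le n^{-12}$. Lemma \ref{flow} converts $\xi+\xi'$ into a weighting $\zeta_1$ of norm $o(1)$. The weighting $\zeta_0+\zeta_1$ gives the required $\pi$.
\end{proof}

\subsection{Exhausting the layers}\label{march}
After removing $\mc D$ we run the stages in order. A template step takes time $\Delta$, and uses the probabilities $\pi$ of Lemma \ref{equal}. After it, we multiply $p_\Lambda$ by $1-\lambda_\Lambda\Delta$ for each current layer, and by $1-\lambda\Delta$ for the hole layer. A stage has three parts, of which the first stage has only the last.
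\begin{itemize}
\item[(I)] Make template steps with $\lambda=100\delta^{-4}\log n$ for time $\delta^4$.
\item[(II)] Fix a hole switch $s_t$. For $X$ in the hole layer, let $\nu_X$ be the distribution of $gT_\tau\setminus\{X\}$, given that the left head of $gs_t$ is $X$. Go through the hole layer in a fixed order. If $X$ is still free, choose such a $g$ with probability proportional to $Z(gT_\tau\setminus\{X\})$. Perform $gs_t$, and remove the $d$-wreath through $X$.
\item[(III)] Make template steps with $\lambda=0$ until the old layer has $p_\Lambda\le\eps$. Then freeze it.
\end{itemize}
We finish after part (II) of the stage whose hole layer is the last layer of positive height.

We halt if (C1)--(C3), (E2), the hypotheses of Lemma \ref{equal} at a template step, or the bound (\ref{pairs}) below would fail. We now show that, on the almost certain events, none of these is ever the first to fail. Condition (E2) follows from Lemma \ref{conc}(ii) and (D4). Condition (C1) is trivial for template steps, and follows from Lemma \ref{conc}(i) in part (II).

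\textit{Densities.} In (I) and (III), each current $p_\Lambda$ decreases at speed $(1+o(1))\sigma_\Lambda$. So a stage lasts for time at most $\delta^{-3}$, and $p_\Lambda$ falls by at most $2\delta^2$ during (I). For even $n$, this gives all the required lower bounds on $p_\Lambda$. For odd $n$, it suffices to show that at least a $\delta/2$ fraction of $\Lambda_\tau$ stays free during (III).

Give each edge containing $\infty$ weight $n-k$, and every other edge weight $-k$. Regular families have weight zero. Join each edge $A$ avoiding $\infty$ to the edges $A-x+\infty$. In this bipartite graph the degrees are the absolute values of the weights, and only consecutive layers are joined. Therefore the total weight of $\bigcup_{i\le\tau}\Lambda_i$ has the sign of the weights in $\Lambda_\tau$, and has absolute value
\[
S=(\tau+1)|\Lambda_{\tau+1}|\ge(\delta n-11)|\Lambda_\tau| .
\]
By (D1), the free edges in the current layers have the same weight as $\mc M\cap\bigcup_{i\le\tau}\Lambda_i$. This is the negative of the weight of $\mc M\cap\bigcup_{i>\tau}\Lambda_i$.

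If $\tau\le\tau^*$, then (\ref{sizes}) and (D3) show that $S\ge n|\Lambda_\tau|/D^3$, and that $\mc M$ omits at most $\delta^{1/4}|\Lambda_\tau|$ edges of the layers with $i\le\tau$. If $\tau>\tau^*$, then $S\ge n|\Lambda_{\tau+1}|/(2D)$, and $\mc M$ omits at most $\delta^{1/4}|\Lambda_{\tau+1}|$ edges of the layers with $i>\tau$. In both cases the weight of the free current edges has absolute value $(1+o(1))S$ and the sign belonging to $\Lambda_\tau$. Hence $\Lambda_\tau$ has at least $\delta|\Lambda_\tau|/2$ free edges.

\textit{Pairs.} Apply Lemma \ref{conc}(i) and (\ref{factor}) to $gT_\tau$ conditioned to contain $A$. This shows that, in a template step, the rate at which two distinct edges $A,A'$ are removed together is at most
\begin{equation}\label{pairs}
n^{-1.8},\qquad\text{and at most $n^{-13}$ if they are far apart.}
\end{equation}
This includes edges of the hole layer.

\textit{Part \textup{(II)}.} Fix $\chi\ge0$. Let $Y_\chi$ be the sum of $\nu_X(\chi Z)$ over the holes $X$ left after (I), each term being evaluated just before $X$ is treated. Put $Y_\chi=0$ if we halted before (II). We bound its $m$th moment, where $m=\lceil n^{1.2}\rceil$.

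Consider $X_1,\dots,X_m$ and families $T_j$ in the support of $\nu_{X_j}$. Inequality (\ref{moment}) remains valid if each $T_j$ is ignored from the time when $X_j$ is treated. Let $\mc X=\{X_1,\dots,X_m\}$. Compare $Z(T_1\cup\dots\cup T_m)$ with the martingale defined in the same way, except that during (I) the removal of an edge of $\mc X$ also counts as a hit.

Each hole has rate exactly $\lambda$. So, if all the edges concerned survive, inclusion--exclusion and (\ref{pairs}) show that the additional hitting probabilities sum to at least
\[
|\mc X|\big(100\log n-o(1)\big)\ge99|\mc X|\log n .
\]
The second martingale is then at least $n^{99|\mc X|}$ times the first, and it has mean $1$. We thus gain a factor $n^{-99}$ for each distinct $X_j$. Summing in reverse order as before, and applying Markov's inequality, we find that almost certainly
\[
Y_\chi\le6\max_{|U|\le n^{O(1)}}\Big(n^{-99}\sum_X\nu_X(\chi z^{|T\cap U|})+m\max_X\nu_X(\chi z^{|T\cap U|})\Big),
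\]
where $X$ now runs over the whole hole layer.

For $\chi=1[A\in T]$, the sum over $X$ is at most $n^{1+o(1)}$, by (B4) with root $A$. The maximum over $X$ is at most $n^{-1.9+o(1)}$, by (\ref{zbound}). Also $\nu_X(Z)\ge1/2$ by (E2). So part (II) adds at most $n^{-0.6}$ to $\sum_i\kappa_i(A)$.

If $A,A'$ are far apart, then one of them is at distance at least $\rho_0/2$ from $X$. So $\chi=1[A,A'\in T]$ shows that part (II) adds at most $n^{-11}$ to $\sum_i\kappa_i(A,A')$. For a test $f$ on a current layer, $\chi=f(T)$ shows that it adds at most $n^{-40}$ to $\sum_Af(A)\sum_i\kappa_i(A)$.

Each layer takes part in at most three stages. These bounds, together with (\ref{pairs}), (D3), (D4) and Lemma \ref{equal}, give (C2), (C3) and the statements about $Z(A)$ in (E1).

\textit{Tests.} For a test $f$ on $\Lambda$, consider the difference between the $f$-weight of the free edges and $p_\Lambda$. Each step multiplies it by a number in $[0,1]$, and adds a martingale increment and a drift. The increments are $O(n^{-49})$, and their conditional variances sum to at most $n^{-49+o(1)}$. By Lemma \ref{freedman} and summation by parts, their total effect is $O(n^{-23})$.

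The total drift is $O(n^{-40})$ from part (II), and at most $n^{-11}$ from the time when $\Lambda$ is old. So the difference is at most $2n^{-21}$ until $\Lambda$ becomes old, and at most $n^{-10}$ at all later template steps. This proves (E1).

\textit{Degrees.} Fix two vertices other than $\infty$. The \textit{imbalance} of a layer is the difference of their degrees among its free edges. By (D1), the imbalances of the working layers always sum to zero.

The uniform distribution on the edges of a layer through a given vertex is a test. So a layer $\Lambda$ that has never been old has imbalance $O(n^{-21}|\Lambda|)$. The layers of index greater than $\tau$ are still untouched. Their total imbalance is therefore also the negative of the initial total imbalance of the other working layers. By (\ref{sizes}), one of these two sums involves only layers of size at most $n^{o(1)}N$. Hence all the layers after the old one have total imbalance at most $n^{-19}N$.

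When the old layer is frozen, all earlier working layers are empty. Its imbalance is then at most $n^{-19}N$. During part (I) of the next stage its edges have exactly equal rates, so its imbalance only contracts, apart from the martingale errors just bounded. Thus the hole layer has imbalance at most $n^{-18}N$. Since the imbalances sum to zero, that of the old layer is at most $n^{-17}N$. This proves (E3).

\medskip
With positive probability, then, the process finishes without halting. It has covered $\Omega\setminus(\mc D\cup\mc L)$ by disjoint $d$-wreaths, where $\mc L$ is a family of free edges of height at most $0$. Since $n/d$ divides $\binom nk$, we have $\deg\Omega\in\Z w$, and so $\deg(\mc D\cup\mc L)\in\Z w$. By (D2), $\mc D\cup\mc L$ is decomposable. Hence $\Omega$ is decomposable, contrary to the choice of our sequence. Theorem \ref{thm} follows. \qed

\section{Remaining Cases}\label{rem}

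We have not proved either conjecture for all $n$ and $k$, and we have made no attempt to compute $c$ or $n_0$. Condition (A1) ensures that all the classes of pairs in (B3) are large. Condition (A2) is needed because, when $3k$ is very close to $n$, a switch almost determines a third window, namely the complement of its two tails. Condition (A3) is used only to construct the labels in Lemma \ref{template}. The coprime case with $k$ or $n-2k$ below $n^{1-c}$ seems to require a different choice of layers.

\begin{thebibliography}{99}
\footnotesize
\bibitem{Bah1} M.A. Bahmanian, Detachments of amalgamated 3-uniform hypergraphs: factorization consequences, J. Combin. Des. 20 (2012), 527--549; arXiv:1710.03847.
\bibitem{Bah2} M.A. Bahmanian, Detachments of hypergraphs I: the Berge--Johnson problem, Combin. Probab. Comput. 21 (2012), 483--495.
\bibitem{Bah3} M.A. Bahmanian, Connected Baranyai's theorem, Combinatorica 34 (2014), 129--138.
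\bibitem{BS} R.F. Bailey, B. Stevens, Hamiltonian decompositions of complete $k$-uniform hypergraphs, Discrete Math. 310 (2010), 3088--3095.
\bibitem{Bar} Zs. Baranyai, On the factorization of the complete uniform hypergraph, in: Infinite and Finite Sets I, Colloq. Math. Soc. J\'anos Bolyai 10, North-Holland, 1975, 91--108.
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo, D. Osthus, Edge-decompositions of graphs with high minimum degree, Adv. Math. 288 (2016), 337--385.
\bibitem{Ben} V.E. Bene\v s, Optimal rearrangeable multistage connecting networks, Bell System Tech. J. 43 (1964), 1641--1656.
\bibitem{BB} P. Bennett, T. Bohman, A natural barrier in random greedy hypergraph matching, Combin. Probab. Comput. 28 (2019), 816--825.
\bibitem{BD} R. Bubley, M. Dyer, Path coupling: a technique for proving rapid mixing in Markov chains, Proc. 38th FOCS (1997), 223--231.
\bibitem{DP} M. Delcourt, L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.
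\bibitem{Fre} D.A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975), 100--118.
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo, D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, Mem. Amer. Math. Soc. 284 (2023), no. 1406.
\bibitem{JKS} F. Joos, M. K\"uhn, B. Sch\"ulke, Decomposing hypergraphs into cycle factors, arXiv:2104.06333.
\bibitem{Kat} G.O.H. Katona, R\'enyi and the combinatorial search problems, Studia Sci. Math. Hungar. 26 (1991), 363--378.
\bibitem{Kee} P. Keevash, The existence of designs II, arXiv:1802.05900.
\bibitem{KO} D. K\"uhn, D. Osthus, Decompositions of complete uniform hypergraphs into Hamilton Berge cycles, J. Combin. Theory Ser. A 126 (2014), 128--135.
\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, Adv. Math. 356 (2019), 106793.
\bibitem{MSW} T. M\"utze, C. Standke, V. Wiechert, A minimum-change version of the Chung--Feller theorem for Dyck paths, European J. Combin. 69 (2018), 260--275.
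\bibitem{PT} J. Petr, P. Turek, The wreath matrix, arXiv:2501.07269.
\bibitem{Rod} V. R\"odl, On a packing and covering problem, European J. Combin. 6 (1985), 69--78.
\end{thebibliography}

\end{document}
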